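# Cramér–Rao Bound for Quantum Tomography with Bounded Quantum Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimating a $d$-dimensional quantum state to trace-norm error $\varepsilon$ takes $\Theta(d^3/\varepsilon^2)$ copies without quantum memory and $\Theta(d^2/\varepsilon^2)$ copies with unlimited quantum memory. The known intermediate lower bounds assume that the memory is erased after each batch of copies. The case of $q$ qubits that stay coherent throughout the experiment has been open. In this paper, we show that the number of copies in this case is $d^3/(\varepsilon^2\sqrt{\min\{q+1,d^2\}})$, up to logarithmic factors. The same holds for estimating a quantum channel in Choi trace norm, where $d$ is the product of the input and output dimensions. The lower bound combines an averaged form of the Lehmann-unbiased constrained Cramér–Rao bound with a new inequality for the Fisher information of a bounded-memory learner. It is also shown that state tomography with $O(d^2/\varepsilon^2)$ copies requires $\Omega(d^2/\ln(1/\varepsilon))$ qubits. The decrease with the accuracy is real: this memory bound is attained within a constant factor for fixed $\varepsilon$, and within a factor $O(\ln d)$ for all $\varepsilon\ge e^{-d}$.

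## I. Introduction

In quantum tomography, an unknown $d$-dimensional state is estimated from independent copies. The number of copies needed for trace-norm error $\varepsilon$ is $\Theta(d^2/\varepsilon^2)$ if all the copies are measured jointly [2], [3], and $\Theta(d^3/\varepsilon^2)$ if they are measured one at a time [4]. Joint measurements require quantum memory, which is far more expensive than classical memory.

Chen, Li, and Liu [5] initiated the study of the tradeoff for *batch* learners, which measure $t$ copies jointly and keep no quantum information between batches. The complexity in this model is now known to be $\Theta(d^3/(\varepsilon^2\sqrt{\min\{t,d^2\}}))$. The upper bound is due to Pelecanos, Spilecki, and Wright [6], and the lower bound to Keskin, Luo, Majid, and Radzihovsky [7] and to Nayak and Zhou [8]. These lower bounds add Fisher information over batches, so they rely on the memory being erased.

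A general learner need never erase its memory, and it may store a little information about very many copies. Lower bounds for such learners were posed as an open problem in [5], even for a processor with room for only two copies. Hu et al. [9] studied how much memory sample-optimal tomography needs and showed that $O(d^2\ln(d/\varepsilon))$ qubits suffice. Bravo-Prieto, Gong, and Mele [10] determined the complexity of channel tomography without memory and left the case of limited memory open. Bounds that allow persistent memory are known for Pauli observables [11], [12] and stabilizer states [13], but they concern memories no larger than one copy. To our knowledge, nothing better than $\Omega(d^2/\varepsilon^2)$ was known for tomography with $q\ge\log_2 d$ persistent qubits.

In this paper, these questions are answered up to logarithmic factors. We start from the approach of Nitzan, Routtenberg, and Tabrikian [1] to constrained estimation. They restrict only the component of the bias tangent to the constraint set, and they compensate by adding a curvature term to the score. On a compact group, the identity behind their bound holds on average for *every* estimator. This reduces tomography to bounding the trace of a Fisher information matrix (FIM). Our main step shows that, for $q\ge1$, a memory of $q$ qubits increases this trace by a factor of at most $\sqrt q$, up to logarithms. We also construct a sample-optimal learner whose memory *decreases* as the accuracy improves. At $\varepsilon=e^{-d}$ it keeps $O(d\ln d)$ qubits, whereas sample-optimal batches must contain $\Omega(d^2)$ copies [7].

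Section II gives the model and the background. The constrained bound is derived in Section III and applied to bounded memory in Section IV. Two learners that nearly attain the bounds are presented in Section V, and Section VI concludes.

## II. Notations and background

### A. Notations and model

The trace, Frobenius, and operator norms are $\|\cdot\|_1$, $\|\cdot\|_F$, and $\|\cdot\|$. The last symbol also denotes the norm of a vector. The entropy $S$, relative entropy $D$, and mutual information $\mathrm I$ are in nats, and $\ln_+x=\max\{\ln x,0\}$. The letters $c,C$ denote positive absolute constants that may change between occurrences.

The unknown is a channel with input dimension $a\ge1$ and output dimension $b\ge2$, and $d=ab$. We identify it with its normalized Choi state $\rho$, so that it maps $\sigma$ to $a\,\mathrm{Tr}_{\rm in}[(\sigma^T\otimes I)\rho]$. State tomography is the case $a=1$, in which a query returns a copy of $\rho$.

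**Definition 1.** An *$(n,q)$-learner* has a quantum memory $M$ of dimension $2^q$, initially in a pure state, and unlimited classical memory. In round $i=1,\dots,n$ it

1. applies an isometry from $M$ to the channel input and a workspace of any finite dimension;
2. queries the channel once;
3. applies an instrument from the channel output and the workspace to $M$, and records the outcome $z_i$.

Each operation may depend on all earlier outcomes. The learner is *$\varepsilon$-accurate* if, for every channel, an estimate $\hat\rho(z)$ computed from $z=(z_1,\dots,z_n)$ satisfies $\|\hat\rho-\rho\|_1\le\varepsilon$ with probability at least $2/3$.

Only the qubits kept between rounds are counted, as in [12]. The bounded processors of [5] are a special case. Outcomes may be continuous, in which case probabilities are read as densities. The diamond norm dominates the Choi trace norm, so our lower bounds also hold in the diamond norm.

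Let $\mathcal X$ be the space of Hermitian $d\times d$ matrices with $\mathrm{Tr}_{\rm out}X=0$, and let $\rho_X=(I+X)/d$. The law of $z$ under $\rho_X$ is $p_X$. The FIM trace, in Frobenius-orthonormal coordinates on $\mathcal X$, is
$$\mathcal J(X)=\mathbb E_X\|\nabla_X\ln p_X(z)\|_F^2 .$$

### B. Known results

Besides standard entropy and Gaussian inequalities, we use three facts.

**(F1)** [6] Joint measurements on batches of $t$ copies estimate a $d$-dimensional state to trace-norm error $\varepsilon$, with probability $0.99$, from $O(d^3/(\varepsilon^2\sqrt{\min\{t,d^2\}}))$ copies.

**(F2)** Let $\Pi_\lambda$, $\lambda\vdash t$, be the Schur–Weyl projectors on $(\mathbb C^d)^{\otimes t}$. Then $\sum_\lambda\lambda_1\mathrm{Tr}(\Pi_\lambda)/d^t\le t/d+2\sqrt t$ [14, Theorem 1.4].

**(F3)** In every unitarily invariant norm, the norm of $e^{A}$ is at most that of $e^{(A+A^\dagger)/2}$ [15, Theorem IX.3.1].

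## III. Unbiasedness under constraints

### A. C-unbiasedness

Consider a parameter $\Theta\in\mathbb C^{r\times r}$ under the constraint $\Theta^\dagger\Theta=I$, with the inner product $\langle A,B\rangle=\mathrm{Re\,Tr}(A^\dagger B)$. Let $T_1,\dots,T_{r^2}$ be an orthonormal basis of the Hermitian matrices, so that $\sum_mT_m^2=rI$. The matrices $u_m(\Theta)=\mathrm i\Theta T_m$ form an orthonormal basis of the tangent space. Let $\partial_m$ denote the derivative along $t\mapsto\Theta e^{\mathrm itT_m}$ at $t=0$.

An estimator with bias $\beta(\Theta)=\mathbb E_\Theta[\hat\Theta-\Theta]$ is *C-unbiased* [1] if $\langle u_m,\beta\rangle=0$ for all $m$. The Lehmann-unbiased constrained Cramér–Rao bound (LU-CCRB) of [1] follows by differentiating this condition along the constraint set and applying the Cauchy–Schwarz inequality.

### B. C-unbiasedness on average

A tomography algorithm need not be C-unbiased. However, invariance of the Haar probability measure gives
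$$\int\partial_m\langle u_m,\beta\rangle\,d\Theta=0\tag{1}$$
for any smooth bias, and this is enough for the argument of [1].

**Proposition 1.** Assume that the likelihood is positive and smooth in $\Theta$, and that differentiation and integration can be interchanged. Let $s_m=\partial_m\ln p_\Theta(z)$ and $\bar J=\int\sum_m\mathbb E_\Theta s_m^2\,d\Theta$. Every bounded estimator satisfies
$$\int\mathbb E_\Theta\|\hat\Theta-\Theta\|_F^2\,d\Theta\ \ge\ \Big(\frac1r+\frac{\bar J}{r^4}\Big)^{-1}.\tag{2}$$

*Proof.* Since $\partial_mu_m=-\Theta T_m^2$, the product rule gives
$$\partial_m\langle u_m,\beta\rangle=\mathbb E_\Theta\langle-\Theta T_m^2+s_mu_m,\ \hat\Theta-\Theta\rangle-1 .$$
Define the auxiliary function $v=-r\Theta+\sum_ms_mu_m$. Summing over $m$ and using (1), we obtain $\int\mathbb E_\Theta\langle v,\hat\Theta-\Theta\rangle\,d\Theta=r^2$. The curvature term $-r\Theta$ is orthogonal to every $u_m$, so $\|v\|_F^2=r^3+\sum_ms_m^2$. The Cauchy–Schwarz inequality gives (2). ∎

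Inequality (2) has the form of the LU-CCRB under a norm constraint. It can also be viewed as a van Trees inequality on a group [16], [17], and we do not claim it as new in that form. Van Trees inequalities are applied to tomography in [8], [18].

## IV. Memory-constrained bound

### A. Derivation of the bound

The following theorem is the main technical result.

**Theorem 2.** For every $(n,q)$-learner and every $X\in\mathcal X$ with $\|X\|\le1/2$, we have $\mathcal J(X)\le4n\kappa$, where $\kappa$ is any of
$$\kappa_1=d,\qquad\kappa_2=1+15\sqrt{q\ln(ea)\ln(en)},$$
and, if $a=1$,
$$\kappa_3=17\sqrt{1+q+q\ln_+\frac n{q+1}} .$$

*Proof.* See Appendix A. ∎

Together with Proposition 1, it gives the query lower bound.

**Theorem 3.** Let $0<\varepsilon\le1/24$. Every $\varepsilon$-accurate $(n,q)$-learner satisfies, for each $\kappa$ of Theorem 2,
$$n\kappa\ge2^{-21}d^3/\varepsilon^2.\tag{3}$$
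In particular,
$$n\ \ge\ \frac{c\,d^3}{\varepsilon^2\min\big\{d,\sqrt{1+q\ln(ea)\ln(d/\varepsilon)}\big\}} .\tag{4}$$

*Proof.* Let $r=a\lfloor b/2\rfloor\ge d/3$ and $\delta=12\varepsilon\le1/2$. Choose two orthogonal output subspaces of dimension $\lfloor b/2\rfloor$ and tensor each with the input space. On the sum of these two spaces define
$$X(\Theta)=\delta\begin{pmatrix}0&\Theta\\ \Theta^\dagger&0\end{pmatrix},$$
and extend it by zero. This is the off-diagonal family of [10], here constrained to unitary $\Theta$. It satisfies $X(\Theta)\in\mathcal X$ and $\|X(\Theta)\|=\delta$. The regularity needed in Proposition 1 follows from (9) in Appendix A.

The derivatives $\partial_mX$ are orthogonal and have squared norm $2\delta^2$. Hence Theorem 2 gives
$$\bar J\le8\delta^2n\kappa.\tag{5}$$

Let $\tilde\Theta$ be a unitary matrix that minimizes $\|\rho_{X(\tilde\Theta)}-\hat\rho\|_1$. We have
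$$\|\rho_{X(\tilde\Theta)}-\rho_{X(\Theta)}\|_1=(2\delta/d)\|\tilde\Theta-\Theta\|_1 .$$
When the learner succeeds, the left side is at most $2\varepsilon$. Then $\|\tilde\Theta-\Theta\|_1\le d/12\le r/4$, so $\langle\tilde\Theta,\Theta\rangle\ge3r/4$. In all cases $\langle\tilde\Theta,\Theta\rangle\ge-r$. Therefore $\mathbb E_\Theta\langle\tilde\Theta,\Theta\rangle\ge r/6$.

The estimator $\hat\Theta=\tilde\Theta/6$ thus has mean-squared error at most $35r/36$, and (2) forces $\bar J\ge r^3/35$. With (5), this proves (3), because $8\cdot144\cdot27\cdot35<2^{21}$.

If $n>d^3/\varepsilon^2$, then (4) is immediate. Otherwise $\ln(en)\le C\ln(d/\varepsilon)$, and (4) follows from (3) with $\kappa_1$ and $\kappa_2$. ∎

### B. Properties of the bound

*1) Relation to known bounds.* For $q=0$, (4) recovers the memoryless bounds of [4] and [10]. For large $q$, it gives the unrestricted rate $d^2/\varepsilon^2$. A processor with room for $t$ copies of a state needs $\tilde\Omega(d^3/(\sqrt t\,\varepsilon^2))$ copies however it reuses its registers, which answers the question in [5]. For channels with $\varepsilon\ge1/\mathrm{poly}(d)$, a gain of $d^\gamma$ over the memoryless rate requires $\tilde\Omega(d^{2\gamma})$ qubits. This is exponential in the number of qubits on which the channel acts.

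*2) Memory needed for the optimal rate.*

**Proposition 4.** For each $A\ge1$ there is $c_A>0$ with the following property. If $a=1$, $\varepsilon\le1/24$, and an $\varepsilon$-accurate $(n,q)$-learner has $n\le Ad^2/\varepsilon^2$, then
$$q+1\ \ge\ c_A\,\frac{d^2}{\ln(1/\varepsilon)}.\tag{6}$$

*Proof.* Let $x=(q+1)/d^2$. We may assume $x\le1$. By (3) with $\kappa_3$,
$$x\ln(eA/\varepsilon^2)+x\ln(1/x)\ge\big(2^{-21}/(17A)\big)^2 .$$
One of the two terms is at least half of the right side. Since $x\ln(1/x)\le\sqrt x$, either case gives (6). ∎

## V. Examples

We compare the bounds with two learners. The first is assembled from known results and shows that (4) is nearly tight. The second shows that the accuracy dependence in (6) cannot be removed.

### A. Batch learner

**Proposition 5.** For all $a,b,q$ and $0<\varepsilon\le1/24$, there is an $\varepsilon$-accurate $(n,q)$-learner with
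$$n\le\frac{C\,d^3}{\varepsilon^2\min\{d,\sqrt{1+q/\ln d}\}}.\tag{7}$$
Moreover, $q=2d^2$ suffices for $n\le Cd^2/\varepsilon^2$.

*Proof.* One query prepares one copy of $\rho$. The memory holds $\lfloor q/\log_2d\rfloor$ copies, which can be measured jointly with the current one. Then (F1) gives (7).

For the second claim, compress each batch of $t=d^2$ copies by streaming Schur sampling, as in [9]. After each copy, the learner records the current partition $\lambda$ and keeps only the irreducible $U(d)$-module of highest weight $\lambda$. A semistandard tableau is determined by the multiplicity of each letter in each row. The module therefore has dimension at most $\binom{t+d^2}{d^2}\le4^{d^2}$. In the last round of the batch, $\rho^{\otimes t}$ is restored by adjoining the maximally mixed state on the symmetric-group module, and (F1) applies. ∎

By (4) and (7), the optimal number of queries is $d^3/(\varepsilon^2\sqrt{\min\{q+1,d^2\}})$, up to factors polynomial in $\ln(d/\varepsilon)$.

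### B. Multiscale learner

The second learner couples each copy weakly to a collection of oscillators and reads them out with delays on about $\ln(1/\varepsilon)$ dyadic scales. The amplitudes of the different scales add in the estimate, while only their squares add in the stored excitation number. More scales therefore require less memory.

**Theorem 6.** Let $a=1$ and $e^{-d}\le\varepsilon\le(3d)^{-7}$. There is an $\varepsilon$-accurate $(n,q)$-learner with
$$n\le\frac{Cd^2}{\varepsilon^2},\qquad q\le C\,d^2\,\frac{\ln\ln(1/\varepsilon)}{\ln(1/\varepsilon)}.\tag{8}$$

*Proof.* See Appendix B. ∎

For fixed $\varepsilon$, Propositions 4 and 5 show that sample-optimal state tomography takes $\Theta(d^2)$ qubits. For $\varepsilon>(3d)^{-7}$, they differ by a factor $O(\ln d)$. In the range of Theorem 6, the gap is $O(\ln\ln(1/\varepsilon))\le O(\ln d)$. Thus (6) is tight within $O(\ln d)$ for all $e^{-d}\le\varepsilon\le1/24$.

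## VI. Conclusion

An averaged form of C-unbiasedness reduces tomography to a bound on the FIM trace, and we bounded this trace for learners with persistent quantum memory. This determines the tradeoff between queries and memory for states and channels, up to logarithmic factors. It also determines the memory needed for sample-optimal state tomography, up to a constant at fixed accuracy and up to $O(\ln d)$ for $\varepsilon\ge e^{-d}$. We have not obtained the exact logarithmic factors, the dependence on the rank, or a matching diamond-norm upper bound for intermediate $q$. No claim is made about gate complexity.

## Appendix A: Proof of Theorem 2

### Reduction to $X=0$

We have $\rho_{X+Y/2}=\frac12\rho_Y+\frac12\rho_{2X}$, and $\rho_{2X}$ is a channel. A learner with access to $\rho_Y$ can simulate a query to $\rho_{X+Y/2}$ by using the known channel $\rho_{2X}$ instead with probability $1/2$. This needs no additional memory. The simulated record has FIM trace $\mathcal J(X)/4$ at $Y=0$. It therefore suffices to prove $\mathcal J(0)\le n\kappa$ for all $(n,q)$-learners.

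Recording Kraus indices cannot decrease Fisher information. We may thus assume that each outcome of each instrument has one Kraus operator. All expectations in this appendix are under $p_0$.

### The score

We realize the $i$th query to $\rho_0$ isometrically. The input is moved to a register $P_i$, and the output is half of a maximally entangled state $\Phi$ whose other half is a register $R_i$. Let $E_i=P_iR_i$. Let $\phi=\phi(z)$ be the state of $E_1\cdots E_n$ given the full record. Subscripts on states denote marginals. Two properties are used.

* **Rank.** Given $y=(z_1,\dots,z_k)$, the state of $E_{\le k}M$ after round $k$ is pure. Hence $\mathbb E[\phi_{E_{\le k}}\mid y]$ has rank at most $2^q$.
* **Causality.** For $j>k\ge0$, we have $\mathbb E[\phi_{E_{\le j}}\mid y]=\mathbb E[\phi_{E_{<j}P_j}\mid y]\otimes I_{R_j}/b$. This holds when $R_j$ is created. Later operations, averaged over their outcomes, do not change this marginal.

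For any input $\sigma$, the operator $\mathrm{Tr}_{PR}[(I+X^T)_{PR}(\sigma_P\otimes\Phi)]$ is the output of the channel $\rho_X$, as one checks on product matrices $X$. By linearity in each query,
$$p_X(z)=p_0(z)\,\mathrm{Tr}\big[\phi\,(I+X^T)^{\otimes n}\big].\tag{9}$$

The space $\mathcal X$ is closed under transposition, and the projection of $\phi_{E_i}$ onto it is $g_i=\phi_{E_i}-\phi_{P_i}\otimes I/b$. Therefore
$$\mathcal J(0)=\mathbb E\Big\|\sum_ig_i\Big\|_F^2=\sum_{i,j}K_{ij},\qquad K_{ij}=\mathbb E\,\mathrm{Tr}(g_ig_j).\tag{10}$$
For a batch of states, this form of the score appears in [5], [7].

We have $K_{ii}\le1$. For $i\ne j$,
$$K_{ij}=\mathbb E\,\mathrm{Tr}[(\phi_{E_i}\otimes\phi_{E_j})F_{ij}],\qquad F_{ij}=\mathrm{SWAP}_{P_iP_j}\otimes(\mathrm{SWAP}_{R_iR_j}-I/b).$$
Here $\|F_{ij}\|\le3/2$ and $\mathrm{Tr}_{R_i}F_{ij}=\mathrm{Tr}_{R_j}F_{ij}=0$.

Let $\{x_\alpha\}$ be an orthonormal basis of $\mathcal X$, so that $\sum_\alpha x_\alpha^2\preceq dI$. Write $x_\alpha^{(i)}$ for $x_\alpha$ acting on $E_i$. A squared mean is at most a second moment, so
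$$\mathcal J(0)\le\sum_\alpha\mathrm{Tr}\Big[(\mathbb E\phi)\Big(\sum_ix_\alpha^{(i)}\Big)^2\Big].$$
The cross terms vanish by causality. Hence $\mathcal J(0)\le nd$, which is the claim for $\kappa_1$.

### Correlations across a cut

**Lemma 7.** Let $\nu$ be a state and let $h$ be Hermitian with $\mathrm{Tr}(\nu h)=0$. Suppose that $|\mathrm{Tr}(\Xi h)|\le\sigma\sqrt{1+D(\Xi\|\nu)}$ for every state $\Xi$. Then $|\mathrm{Tr}(\Xi h)|\le4\sigma\sqrt{D(\Xi\|\nu)}$ for every state $\Xi$.

*Proof.* Restrict to the support of $\nu$ and scale so that $\sigma=1$. Let $Z(w)=\mathrm{Tr}\exp(\ln\nu+wh)$. For real $w$, the Gibbs variational principle states that
$$\ln Z(w)=\max_\Xi\{w\,\mathrm{Tr}(\Xi h)-D(\Xi\|\nu)\}.\tag{11}$$
For $|w|\le1$, this is at most $\max_{x\ge0}(\sqrt{1+x}-x)=1$. By (F3) for the trace norm, $|Z(w)|\le Z(\mathrm{Re}\,w)\le e$ on the complex unit disc. Since $Z(0)=1$ and $Z'(0)=0$, the maximum principle gives $|Z(w)-1|\le4|w|^2$ there.

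Write $D=D(\Xi\|\nu)$. The claim is immediate if $D=0$ or $D\ge1$. Otherwise, (11) with $w=\pm\sqrt D/2$ gives $|\mathrm{Tr}(\Xi h)|\le D/|w|+4|w|=4\sqrt D$. ∎

**Lemma 8.** For $1\le k<n$,
$$\sum_{i\le k<j}K_{ij}^2\le50\,q\ln(ea).$$

*Proof.* Let $\mathsf A=E_1\cdots E_k$, $\mathsf B=E_{k+1}\cdots E_n$, and $y=(z_1,\dots,z_k)$. Define the separable states
$$\Omega^y=\mathbb E[\phi_{\mathsf A}\otimes\phi_{\mathsf B}\mid y],\qquad\Omega=\mathbb E\,\Omega^y .$$
Then $K_{ij}=\mathrm{Tr}(\Omega F_{ij})$ for $i\le k<j$.

*Step 1: the later queries share at most $q$ bits.* In $\Omega^y$, the system $\mathsf B$ is prepared from the classical variable $z$. Data processing and the rank property give $\mathrm I(\mathsf A:\mathsf B)\le S(\mathsf A)\le q\ln2$.

Let $\mathsf B_{<j}=E_{k+1}\cdots E_{j-1}$. By causality, $S(R_j\mid\mathsf B_{<j}P_j)=\ln b$ in $\Omega^y$. The chain rule and strong subadditivity now give
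$$
\begin{aligned}
q\ln2&\ge\sum_{j>k}\mathrm I(\mathsf A:R_j\mid\mathsf B_{<j}P_j)\ \ge\ \sum_{j>k}\big[\ln b-S(R_j\mid\mathsf AP_j)\big]\\
&=\sum_{j>k}D\big(\Omega^y_{\mathsf AE_j}\,\|\,\Omega^y_{\mathsf AP_j}\otimes I/b\big).
\end{aligned}
$$
Let $\nu_j=\Omega_{\mathsf AP_j}\otimes I/b$. Averaging over $y$ and using joint convexity, we obtain
$$\sum_{j>k}D(\Omega_{\mathsf AE_j}\|\nu_j)\le q\ln2.\tag{12}$$

*Step 2: a transport inequality for the earlier queries.* This step follows Marton's chain-rule argument [19]. Fix $j>k$ and a real unit vector $(w_1,\dots,w_k)$. Let $h=\sum_{i\le k}w_iF_{ij}$ and $\mu=\Omega_{\mathsf A}\otimes I_{E_j}/d$.

Let $\Xi$ be a state on $\mathsf AE_j$ with $D(\Xi\|\mu)<\infty$, and put
$$D_i=D(\Xi_{E_{\le i}E_j}\|\mu_{E_{\le i}E_j}),\qquad e_i=D(\Xi_{E_{\le i}E_j}\|\Xi_{E_{<i}P_iE_j}\otimes I_{R_i}/b).$$
Causality and data processing give
$$D_i=e_i+D(\Xi_{E_{<i}P_iE_j}\|\mu_{E_{<i}P_iE_j})\ge e_i+D_{i-1}.$$
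Hence $\sum_ie_i\le D(\Xi\|\mu)$. Since $\mathrm{Tr}_{R_i}F_{ij}=0$, Pinsker's inequality gives $|\mathrm{Tr}(\Xi F_{ij})|\le\frac32\sqrt{2e_i}$. By Cauchy–Schwarz,
$$|\mathrm{Tr}(\Xi h)|^2\le\tfrac92D(\Xi\|\mu).$$

*Step 3: change of reference state.* Since $\phi_{P_j}\preceq I$, we have $\nu_j\preceq a\mu$. Operator monotonicity of the logarithm gives
$$D(\Xi\|\mu)\le D(\Xi\|\nu_j)+\ln a\le\ln(ea)\,\big(1+D(\Xi\|\nu_j)\big).$$
Also, $\mathrm{Tr}(\nu_jh)=0$ because $\mathrm{Tr}_{R_j}F_{ij}=0$. Lemma 7 therefore applies with $\sigma^2=\frac92\ln(ea)$. Taking $\Xi=\Omega_{\mathsf AE_j}$ and maximizing over $w$, we obtain
$$\sum_{i\le k}K_{ij}^2\le72\ln(ea)\,D(\Omega_{\mathsf AE_j}\|\nu_j).$$
Sum over $j$, and use (12) and $72\ln2<50$. ∎

### Summation over the cuts

A pair $i<j$ is separated by $j-i$ cuts. Lemma 8 thus implies
$$\sum_{i<j}(j-i)K_{ij}^2\le50\,nq\ln(ea).\tag{13}$$

Fix an integer $1\le m\le n$. For an integer interval $\mathcal I$ of length $m$, let $G_{\mathcal I}=\sum_{i\in\mathcal I\cap[1,n]}g_i$. Exactly $\max\{m-|i-j|,0\}$ such intervals contain both $i$ and $j$. Hence (10) can be written as
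$$\mathcal J(0)=\frac1m\sum_{\mathcal I}\mathbb E\|G_{\mathcal I}\|_F^2+2\sum_{i<j}\min\Big\{1,\frac{j-i}m\Big\}K_{ij}.\tag{14}$$

We have $\sum_{l\le n}\min\{1,l/m\}^2/l\le\ln(en/m)$. By (13) and Cauchy–Schwarz, the second term of (14) is therefore at most
$$15\,n\sqrt{q\ln(ea)\ln(en/m)} .$$
For $m=1$, the first term is at most $n$. This proves the claim for $\kappa_2$.

Now let $a=1$. We use the batch estimate of [7] and include a short proof. Suppose that $\mathcal I$ contains $t\le m$ rounds, and let $Q=\sum_{i\in\mathcal I\cap[1,n]}\phi_{E_i}\succeq0$. Then $G_{\mathcal I}=Q-tI/d$ and
$$\|G_{\mathcal I}\|_F^2=\mathrm{Tr}(G_{\mathcal I}Q)\le t\,(\|Q\|-t/d).$$

For every unit vector $u$, the operator $\sum_i|u\rangle\langle u|^{(i)}$ on these $t$ registers is at most $\sum_\lambda\lambda_1\Pi_\lambda$. Indeed, no weight of the module $\lambda$ has an entry larger than $\lambda_1$. The average state of the registers is maximally mixed, so (F2) gives $\mathbb E\|Q\|\le t/d+2\sqrt t$.

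Thus $\mathbb E\|G_{\mathcal I}\|_F^2\le2t\sqrt m$, and the first term of (14) is at most $2n\sqrt m$. The choice $m=\min\{n,q+1\}$ proves the claim for $\kappa_3$. ∎

## Appendix B: Proof of Theorem 6

We first treat states very close to $I/d$. Measuring noncommuting observables through Gaussian pointers goes back to Arthurs and Kelly [20], and coupling to a bosonic field was used for optimal qubit estimation in [21]. The new element here is the multiscale readout, which keeps the stored state small.

**Lemma 9.** Let $2\le L\le d$ be integers and let $n_0=4d^2\,2^L$. There is a measurement on $n_0$ copies, with a traceless Hermitian outcome $Y$, such that for every state $\rho\preceq(1+1/n_0)I/d$ and every matrix $A$,
$$\mathbb EY=\rho-I/d,\qquad\mathbb E|\mathrm{Tr}(AY)|^2\le\frac{9\|A\|_F^2}{d\,n_0}.\tag{15}$$
On these states, a learner with $O(d^2\ln L/L)$ qubits reproduces the law of $Y$ within total variation distance $n_0e^{-20d}$.

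*Proof.* The hypothesis gives $\rho^{\otimes n_0}\preceq e\,(I/d)^{\otimes n_0}$. Expectations of nonnegative quantities can therefore be bounded at $I/d$, at the cost of a factor $e$.

*Step 1: the delays.* Divide the copies into $T=2^L$ consecutive slots of $4d^2$ copies. For $0\le l<L$, partition $\{1,\dots,2T\}$ into consecutive intervals of length $2^l$. Let $\mathcal I_l(s)$ be the interval that follows the one containing $s$. For $1\le s\le T$, define
$$f_s=\frac1L\sum_{l=0}^{L-1}2^{-l}\,\mathbf 1_{\mathcal I_l(s)}\in\mathbb R^{2T}.$$
This is a probability vector supported on indices greater than $s$.

For $s\le\tau\le T$, let $f_s^\tau$ be the restriction of $f_s$ to indices greater than $\tau$. Level $l$ contributes to $f_s^\tau$ only if $s$ lies in the level-$l$ interval containing $\tau$ or in the preceding one. Two consequences follow. First,
$$\dim\mathrm{span}\{f_s^\tau:s\le\tau\}\le2L.\tag{16}$$
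Second, each contributing level satisfies $2^{l+1}\ge\tau-s+1$. Summing the norms $2^{-l/2}$ gives $\|f_s^\tau\|\le5/(L\sqrt{\tau-s+1})$, and so
$$\sum_{s\le\tau}\|f_s^\tau\|^2\le25(1+\ln T)/L^2\le50/L.\tag{17}$$

*Step 2: the ideal measurement.* Let $x_1,\dots,x_N$, with $N=d^2-1$, be an orthonormal basis of the traceless Hermitian matrices. The pointer space is $L^2$ of independent standard Gaussian variables $\xi_{\alpha t}$, where $\alpha\le N$ and $t\le2T$. Its initial vector is the constant function $1$. Let $\eta=1/(2\sqrt d)$. Each copy in slot $s$ is acted on by $e^{\mathrm iH_s(\xi)}$ and then discarded, where
$$H_s(\xi)=\eta\sum_{\alpha,t}f_s(t)\,\xi_{\alpha t}\,x_\alpha .$$
At the end, the commuting momenta $p_{\alpha t}=-\mathrm i(\partial/\partial\xi_{\alpha t}-\xi_{\alpha t}/2)$ are measured. Put $p_\alpha=\sum_tp_{\alpha t}$.

Let $\psi$ purify the copies, let $s(j)$ be the slot of copy $j$, and let $W(\xi)=\bigotimes_je^{\mathrm iH_{s(j)}(\xi)}$. Since $\sum_tf_s(t)=1$, Duhamel's formula gives
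$$W^\dagger p_\alpha(W\psi)=\Big(\eta\sum_j\tilde x_{\alpha,s(j)}^{(j)}+\frac{\mathrm i}2\sum_t\xi_{\alpha t}\Big)\psi,\qquad\tilde x_{\alpha,s}=\int_0^1e^{-\mathrm iuH_s}x_\alpha e^{\mathrm iuH_s}du.\tag{18}$$
Each $\tilde x_{\alpha,s}$ is traceless and Hermitian, with Frobenius norm at most $1$.

The law of $H_s$ is invariant under unitary conjugation. By Schur's lemma, $\mathbb E_\xi\tilde x_{\alpha,s}=\gamma_sx_\alpha$, where
$$\gamma_s=\int_0^1\frac{\mathbb E|\mathrm{Tr}\,e^{\mathrm iuH_s}|^2-1}{N}\,du\ \ge\ 1-\frac{d\,\mathbb E\,\mathrm{Tr}H_s^2}N\ \ge\ 1-d\eta^2=\frac34 .$$
The first inequality uses $\cos x\ge1-x^2/2$ and $\mathrm{Tr}H_s=0$.

Let $\Gamma=\eta\sum_j\gamma_{s(j)}$, and define $Y=\Gamma^{-1}\sum_\alpha p_\alpha x_\alpha$ from the measured values. By (18), $\mathbb EY=\rho-I/d$.

At $\rho=I/d$, the terms of (18) for different copies are orthogonal. Hence $\mathbb Ep_\alpha^2\le\eta^2n_0/d+T/2=3T/2$. Since $\Gamma^2\ge\frac9{16}\eta^2n_0^2=\frac9{16}dTn_0$, we obtain
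$$\mathbb E(\mathrm{Tr}\,x_\alpha Y)^2\le3/(dn_0).$$
The same calculation applies to any unit traceless Hermitian matrix in place of $x_\alpha$. Splitting $A$ into Hermitian and anti-Hermitian parts and including the factor $e$ gives (15).

*Step 3: few excitations are stored.* Consider any round in slot $\tau$. Let $\Psi(\xi)$ be the joint vector after that round, for input $I/d$. Let $\mathsf N_\tau$ be the total Hermite degree in the variables $\xi_{\alpha t}$ with $t>\tau$.

Put $\theta=L/(200d)$, and let $\xi'$ be an independent copy of $\xi$. Define $\zeta_{\alpha t}=\xi_{\alpha t}$ for $t\le\tau$, and
$$\zeta_{\alpha t}=\sqrt{1+\theta/2}\;\xi_{\alpha t}+\mathrm i\sqrt{\theta/2}\;\xi'_{\alpha t}\qquad(t>\tau).$$
Each variable of the second kind has $\mathbb E\zeta^2=1$ and $\mathbb E|\zeta|^2=1+\theta$. The generating function of the Hermite polynomials then gives $\mathbb E[\mathrm{He}_k(\zeta)\overline{\mathrm{He}_l(\zeta)}]=k!\,(1+\theta)^k\delta_{kl}$. Consequently,
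$$\langle\Psi,(1+\theta)^{\mathsf N_\tau}\Psi\rangle\le\mathbb E\|\Psi(\zeta)\|^2.\tag{19}$$
For polynomials, (19) holds with equality. The function $\Psi$ is entire of exponential type, so (19) follows from its Taylor polynomials by dominated convergence and Fatou's lemma.

The anti-Hermitian part of $H_s(\zeta)$ is $\mathrm iV_s$, where $V_s=\eta\sqrt{\theta/2}\,\|f_s^\tau\|\,G_s$. Each $G_s$ has the law of a standard Gaussian traceless Hermitian matrix $G$. By (F3) for the Frobenius norm, and by Hoeffding's lemma for the eigenvalues of $V_s$,
$$d^{-1}\|e^{\mathrm iH_s(\zeta)}\|_F^2\le d^{-1}\mathrm{Tr}\,e^{-2V_s}\le e^{2\|V_s\|^2}.$$
The quantity $\|\Psi(\zeta)\|^2$ is the product of the left sides over the copies received so far. Hence
$$\|\Psi(\zeta)\|^2\le\exp\Big(d\theta\sum_{s\le\tau}\|f_s^\tau\|^2\|G_s\|^2\Big).$$

By (17), the coefficients in the exponent sum to at most $1/4$. By Jensen's inequality, the right side of (19) is at most $\mathbb Ee^{\|G\|^2/4}$. This is at most $e^{Cd}$, by the Gaussian tail bound $\Pr(\|G\|>C\sqrt d+x)\le e^{-x^2/2}$.

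Take $k_0=\lceil C'd^2/L\rceil$, where $C'\ge1$ is a sufficiently large absolute constant. By Markov's inequality, in every round and for every admissible $\rho$,
$$\Pr(\mathsf N_\tau>k_0)\le e^{1+Cd}(1+\theta)^{-k_0}\le\tfrac14e^{-40d}.\tag{20}$$

*Step 4: implementation.* After each round in slot $\tau$, the learner tests whether $\mathsf N_\tau\le k_0$ and aborts if not. By (20) and a telescoping sum, the unnormalized final vector without an abort is within $n_0e^{-20d}/2$ of the ideal one. This gives the total variation bound.

The momenta with $t\le\tau$ commute with all couplings and tests from slot $\tau$ onward. The learner therefore measures those with $t=\tau$ at the start of slot $\tau$. It measures all remaining momenta in the last round.

By (16), the state depends on the unmeasured variables only through at most $2LN$ linear forms. The tests preserve this property, because total Hermite degree is invariant under rotations. Between rounds, the state is thus supported on polynomials of degree at most $k_0$ in $2LN$ variables. This space has dimension
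$$\binom{2LN+k_0}{k_0}\le(e+2eL^2)^{k_0}.$$
Each round is an instrument from one such space and a fresh copy to the next such space. Hence $q=O(d^2\ln L/L)$. ∎

### Reduction of a general state to Lemma 9

By (F1) with $t=1$, we first use $O(d^2/\varepsilon^2)$ copies and no memory to obtain a state $\sigma=\sum_j\lambda_j|j\rangle\langle j|$. With probability $0.99$, it satisfies $\|\sigma-\rho\|_1\le\varepsilon\sqrt d$. We condition on this event.

Next, we apply the splitting channel of [5]. Let $m_j$ be the least power of two that is at least $\max\{1,d\lambda_j\}$. Then $d'=\sum_jm_j$ lies in $[d,3d]$. Let $\mathcal S$ be the channel that draws $s$ uniformly modulo $\max_jm_j$ and applies the isometry $|j\rangle\mapsto|j,\,s\bmod m_j\rangle$.

Put $m_{jk}=\max\{m_j,m_k\}$. For any matrix $\Delta$,
$$\Delta_{jk}=\sum_{s=0}^{m_{jk}-1}\langle j,s\bmod m_j|\,\mathcal S(\Delta)\,|k,s\bmod m_k\rangle=\mathrm{Tr}\big(A_{jk}\mathcal S(\Delta)\big),\tag{21}$$
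because each summand equals $\Delta_{jk}/m_{jk}$. The matrix $A_{jk}$ defined by (21) has $\|A_{jk}\|_F^2=m_{jk}$.

Since $\mathcal S(\sigma)\preceq I/d\preceq3I/d'$, the known matrix $I/d'-\mathcal S(\sigma)/3$ is positive semidefinite with trace $2/3$. Within a round, a copy of $\rho$ can therefore be converted to a copy of
$$\rho'=I/d'+\tfrac13\mathcal S(\rho-\sigma)\preceq(1+d^{3/2}\varepsilon)\,I/d' .$$

Apply Lemma 9 in dimension $d'$ with $L=\lfloor\frac12\log_2(1/\varepsilon)\rfloor$. The assumptions on $\varepsilon$ give $2\le L\le d'$ and
$$n_0d^{3/2}\varepsilon\le36\,d^{7/2}\sqrt\varepsilon\le1,$$
so $\rho'$ is admissible.

Repeat the measurement of Lemma 9, reusing the memory, until the number $n'$ of copies used first reaches $1620\,d^2/\varepsilon^2$. Then $n'\le1621\,d^2/\varepsilon^2$. Let $\bar Y$ be the average outcome, and output
$$\hat\rho_{jk}=\sigma_{jk}+3\,\mathrm{Tr}(A_{jk}\bar Y).$$

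For the ideal measurement, (15) and (21) show that $\hat\rho$ is unbiased. Since $\sum_{j,k}m_{jk}\le2dd'$,
$$\mathbb E\|\hat\rho-\rho\|_1^2\le d\,\mathbb E\|\hat\rho-\rho\|_F^2\le d\sum_{j,k}\frac{81\,m_{jk}}{d'n'}\le\frac{162\,d^2}{n'}\le\frac{\varepsilon^2}{10}.$$
By Markov's inequality, the error exceeds $\varepsilon$ with probability at most $0.1$.

The bounded-memory implementation changes this probability by at most $n'e^{-20d}\le1621\,d^2e^{-18d}<0.01$. Including the preliminary estimate, the failure probability is below $1/3$. The memory is $O(d^2\ln L/L)$, which proves (8). ∎

## References

[1] E. Nitzan, T. Routtenberg, and J. Tabrikian, "Cramér-Rao bound for constrained parameter estimation using Lehmann-unbiasedness," arXiv:1802.02384.

[2] J. Haah, A. W. Harrow, Z. Ji, X. Wu, and N. Yu, "Sample-optimal tomography of quantum states," *IEEE Trans. Inf. Theory*, 2017.

[3] R. O'Donnell and J. Wright, "Efficient quantum tomography," arXiv:1508.01907.

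[4] S. Chen, B. Huang, J. Li, A. Liu, and M. Sellke, "When does adaptivity help for quantum state learning?" in *Proc. FOCS*, 2023.

[5] S. Chen, J. Li, and A. Liu, "An optimal tradeoff between entanglement and copy complexity for state tomography," arXiv:2402.16353.

[6] A. Pelecanos, J. Spilecki, and J. Wright, "The debiased Keyl's algorithm: a new unbiased estimator for full state tomography," arXiv:2510.07788.

[7] U. Keskin, J. Luo, M. Majid, and M. Radzihovsky, "Tight lower bounds for state tomography with limited entanglement," arXiv:2609.05718.

[8] A. Nayak and X. Zhou, "Optimal low-rank quantum state tomography with bounded-sample joint measurements," arXiv:2609.10514.

[9] Y. Hu, E. Cervero-Martín, E. Theil, L. Mančinska, and M. Tomamichel, "Sample optimal and memory efficient quantum state tomography," arXiv:2410.16220.

[10] C. Bravo-Prieto, W. Gong, and A. A. Mele, "Quantum memory advantage for quantum process tomography," arXiv:2607.13476.

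[11] S. Chen, J. Cotler, H.-Y. Huang, and J. Li, "Exponential separations between learning with and without quantum memory," in *Proc. FOCS*, 2021.

[12] Y. Tao and H. Shen, "Structural lower bounds for quantum property estimation with persistent memory," arXiv:2611.05792.

[13] S. Arunachalam and L. Schatzki, "Optimal stabilizer testing and learning with limited quantum memory," arXiv:2607.02444.

[14] R. O'Donnell and J. Wright, "Efficient quantum tomography II," arXiv:1612.00034.

[15] R. Bhatia, *Matrix Analysis*. Springer, 1997.

[16] P. E. Jupp, "A van Trees inequality for estimators on manifolds," *J. Multivariate Anal.*, 2010.

[17] M. Wahl, "Lower bounds for invariant statistical models with applications to principal component analysis," arXiv:2005.06869.

[18] R. D. Gill and S. Massar, "State estimation for large ensembles," *Phys. Rev. A*, 2000.

[19] K. Marton, "A simple proof of the blowing-up lemma," *IEEE Trans. Inf. Theory*, 1986.

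[20] E. Arthurs and J. L. Kelly, "On the simultaneous measurement of a pair of conjugate observables," *Bell Syst. Tech. J.*, 1965.

[21] M. Guţă, B. Janssens, and J. Kahn, "Optimal estimation of qubit states with continuous time measurements," *Commun. Math. Phys.*, 2008.
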